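# Lowering the exponent in Khovanskii's fewnomial bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ equations in $n$ variables, with $n+k+1$ monomials and real exponents, have at most $3^{k^2/6+O(k^{5/3})}n^k$ nondegenerate positive solutions. This replaces the factor $2^{k^2/2}$, present in the general fewnomial bounds since 1980, by $2^{(0.2641\ldots+o(1))k^2}$. The same improvement holds in Khovanskii's theorem on exponential polynomials.

## 1. Introduction

A solution of a square system is *nondegenerate* if the Jacobian is invertible there. Khovanskii [Kh] proved that a system
$$P_i(x,e^{a_1\cdot x},\dots,e^{a_k\cdot x})=0\qquad(i=1,\dots,n;\ x\in\mathbb R^n), \tag{1}$$
with real polynomials $P_i$ of degrees $\delta_i\ge1$, has at most
$$2^{\binom k2}\,\delta_1\cdots\delta_n\,(1+\delta_1+\dots+\delta_n)^k$$
nondegenerate solutions.

Let $\Xi_{n,k}$ be the largest number of nondegenerate positive solutions of $n$ equations in $n$ variables with $n+k+1$ monomials in total. Real exponents are allowed. The successive upper bounds are as follows.

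| Source | Upper bound for $\Xi_{n,k}$ |
|---|---|
| Khovanskii [Kh], 1980 | $2^{\binom{n+k}2}(n+1)^{n+k}$ |
| Bihan–Sottile [BS], 2007 | $\frac{e^2+3}{4}\,2^{\binom k2}n^k$ |
| Wang–Wang [WW], 2026 | $\frac32\,2^{\binom k2}n^k$ for $n\ge2$ |

The finer bound in [WW] is also built from factors that double at each step. The best general lower bound is $\binom{n+k}{n}$ [Bi, WW].

Khovanskii's bound has long been believed not to be sharp when the number of transcendental functions is large; see [Ze, B+]. To our knowledge, it has remained open whether the leading term $k^2/2$ of the exponent can be lowered, either for (1) or for fewnomials. We show that it can.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $n,k\ge1$ and $z=(z_1,\dots,z_{n+k})$, and for each $l$ let $Z_l$ be either $z_l$ or $e^{z_l}$. Let $P_1,\dots,P_n$ be real polynomials of degrees at most $\delta_1,\dots,\delta_n\ge1$, and let $L_1,\dots,L_k$ be affine functions. Then the system*
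$$P_1(Z)=\dots=P_n(Z)=L_1(z)=\dots=L_k(z)=0$$
*has at most*
$$3^{k^2/6+Ck^{5/3}}\;\delta_1\cdots\delta_n\,(\delta_1+\dots+\delta_n)^k$$
*nondegenerate real solutions.*

**Corollary 2.** *The same bound holds for (1). Moreover, for all $n,k\ge1$,*
$$\Xi_{n,k}\le 3^{k^2/6+Ck^{5/3}}\,n^k .$$

*Proof.* For (1), introduce $k$ new variables equal to the $a_j\cdot x$.

For a fewnomial system with exponents $a_0,\dots,a_{n+k}$, divide by $x^{a_0}$ and put $z_l=(a_l-a_0)\cdot\log x$. If a nondegenerate solution exists, the vectors $a_l-a_0$ span $\mathbb R^n$. Then $x\mapsto z$ is a diffeomorphism from the positive orthant onto a subspace $L_1=\dots=L_k=0$. The equations have degree one in the $e^{z_l}$. ∎

This improves the previous bounds by a factor $2^{(0.2358\ldots-o(1))k^2}$, uniformly in $n\ge2$. The gain is asymptotic in $k$. We do not decide whether a quadratic exponent is necessary, and we do not treat arbitrary Pfaffian chains.

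**Solutions as fibres.** Deshpande and Müller [DM], building on [MR], view the positive solutions for all parameter values as the fibres of one map on the coefficient polytope. In logarithmic form this is the Gale dual map of [BS]. By Hadamard's theorem, every fibre is one nondegenerate point exactly when the map is proper and has no singular points.

We also view the solutions as a fibre. In Theorem 1, the set $\{P=0\}$ plays the role of the polytope and $(L_1,\dots,L_k)$ is the map. Our argument resembles Hadamard's criterion in that we make the map proper and charge the points of a fibre to its singularities.

**Method.** The classical Khovanskii–Rolle step removes one transcendental equation and doubles a degree. We follow five such steps at once and sort the outcomes by singularity type. There are five outcomes. They remove $r=1,2,3,4,5$ transcendental equations and multiply the size of the system by $1,2,3,4,6$, respectively. Each factor is at most $3^{r/3}$. A weighted Bézout count then turns the growth rate $3^{1/3}$ into the bound $3^{k^2/6}$.

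We describe singularities by test curves, as in [Ga, BSz]. Lemma 10 is a form of Wigner's "$2n+1$ rule" from perturbation theory. Kernel vectors of the first Jacobian are also used in [WW].

All constants in $O(\cdot)$ are absolute. A set of equations is *regular* at a solution if their differentials are independent there.

## 2. Weighted systems

A *system* $S$ consists of the following data.

- Variables $z_1,\dots,z_N$, each either *ordinary* ($Z_l=z_l$) or *exponential* ($Z_l=e^{z_l}$). Each $Z_l$ has a real weight $w_l>0$.
- Functions $g_1,\dots,g_E$, where $E\le N$, with assigned real degrees $d_i>0$. Each $g_i$ is a polynomial in $Z$ of weighted degree at most $d_i$, plus a linear form in the exponential variables $z_l$.
- An integer $0\le s\le E$ such that $g_1,\dots,g_{E-s}$ are *algebraic*, meaning that their linear forms are zero.

The *excess* is $\nu=N-E$. Put $w_l^*=w_l$ for ordinary variables and $w_l^*=0$ for exponential ones. Then $\partial g_i/\partial z_l$ is algebraic of weighted degree at most $d_i-w_l^*$.

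The system is *normalized* if all $w_l\le1$, all $d_i\le2$, and the exponential variables have total weight at most $1$.

If $s\ge1$, let $\#S$ be the number of nondegenerate critical points of $g_E$ on the regular part of $\{g_1=\dots=g_{E-1}=0\}$. If $s=\nu=0$, let $\#S$ be the number of nondegenerate solutions of $g=0$. Any finite set of such points persists under small perturbations of the functions. Below, $M$ is a positive real number.

We use two invariants:
$$B=\frac{\prod_{i\le E-s}d_i}{\prod_l w_l},\qquad K=\sup_\chi\Big|\sum_i\chi(d_i)-\sum_l\chi(w_l^*)\Big|.$$
The supremum is over all $1$-Lipschitz functions $\chi:\mathbb R\to\mathbb R$ with $\chi(0)=0$.

The weighted Bézout theorem [Mo, Theorem VIII.2] bounds the number of isolated zeros of a square polynomial system by the product of the weighted degrees divided by the product of the weights. It extends from integer to real weights by scaling and approximation. Hence
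$$\#S\le B\qquad\text{if }s=\nu=0. \tag{2}$$

### Operations on systems

New variables are always ordinary. New functions are always algebraic and are placed at the front of the list.

*Rescaling by $\tau$* divides all weights and degrees by $\tau$. Its effect is
$$K\mapsto K/\tau,\qquad B\mapsto \tau^{s+\nu}B. \tag{3}$$

An *elementary change* is one of the following:

- adding a variable of weight in $[1/6,10]$, or a function of degree in that interval;
- deleting one of the last $s$ functions, of degree at most $2$, and lowering $s$ by one;
- raising the assigned degree of one of the last $s$ functions to $2$.

Each changes $K$ and $\log B$ by $O(1)$.

Fix $\sigma=2.05$, and note that $2<\sigma<3^{2/3}$. For a normalized system $S$, a *block* is a collection of new variables and functions of one of the following shapes. Here $1\le l\le N$ and $1\le i\le E-1$.

| Block | Weights of variables | Degrees of functions |
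|---|---|---|
| $T_j$, for $j=1,2$ | $w_l^*+j$ | $d_i+j$ |
| $T_j^*$, for $j=0,1,2$ | $\sigma+j-d_i$ | $\sigma+j-w_l^*$ |

**Lemma 3.** *Each block of $S$ that is added increases $K$ by at most $K(S)+O(\nu(S)+1)$, and increases $\log B$ by at most $O(K(S)+\nu(S)+1)$.*

*Proof.* For a Lipschitz function $\chi$ on $[0,2]$, the definition of $K$ gives
$$\Big|\sum_{i<E}\chi(d_i)-\sum_l\chi(w_l^*)\Big|\le \operatorname{Lip}(\chi)\,K+(\nu+1)\max|\chi| .$$
For the first claim, apply this to $\chi_0(t+j)$ or $\chi_0(\sigma+j-t)$, where $\chi_0$ is a test function in the definition of $K$. For the second, apply it to $\log(t+j)$ with $j\geq1$, or to $\log(\sigma+j-t)$. These functions are $20$-Lipschitz and uniformly bounded on $[0,2]$. ∎

To *compactify* a normalized system, add variables $u_1,u_2$ of weight $1$ and the two functions
$$u_1\prod_{l\text{ exponential}}Z_l-1,\qquad u_1^2+u_2^2+\sum_l Z_l^2-R,$$
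each of degree $2$. Their common zero set is compact: all $Z_l$ are bounded, and the exponential ones are bounded away from zero. It stays compact under small changes of the constant terms. For large $R$, it is a trivial double cover of $z$-space near any prescribed finite set. The system remains normalized, with the same $s$ and $\nu$.

### The classical step

**Lemma 4.** *Let $S$ be normalized with $\nu=0$ and $s\ge1$. Suppose $g=0$ has at least $M$ nondegenerate solutions. Then $O(1)$ elementary changes and a perturbation give a normalized system $S'$ with $s'=s$, $\nu'=0$ and $\#S'\ge M$.*

*Proof.* Compactify. By Sard's theorem, we can perturb the constant terms so that all functions but the last define a regular compact curve.

Raise the degree of the last function to $2$ and add to it a small generic linear form in $Z$. Since $z\mapsto Z$ is an embedding, it becomes a Morse function on the curve. It still has at least $M$ zeros there. On each circle it has at least as many critical points as zeros. ∎

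**Lemma 5.** *Let $S$ be normalized with $s\ge1$ and $\#S\ge M$. There is a normalized $S'$ with $s'=s-1$, $\nu'=0$, $\#S'\ge M$, and*
$$K'\le\tfrac23K+O(\nu+1),\qquad \log B'\le\log B+s'\log3+O(K+\nu+1).$$

*Proof.* Introduce multipliers $\lambda_1,\dots,\lambda_{E-1}$ and the functions
$$\partial_{z_l}\Big(g_E+\sum_{i<E}\lambda_ig_i\Big)\qquad(1\le l\le N).$$
These form a block $T_0^*$. Delete $g_E$. The result is a square system, and each point counted by $\#S$ gives a nondegenerate solution of it.

Rescaling by $3$ makes this system normalized. If $s\ge2$, apply Lemma 4. The estimates follow from Lemma 3 and (3). ∎

## 3. Generic maps to $\mathbb R^5$

We use the following classical classification [Ma, AGV].

**Fact 6.** *Let $X$ be a manifold of dimension at least $7$. There is a countable family of submanifolds of $J^6(X,\mathbb R^5)$ with the following property. If $j^6f$ is transverse to all of them, then near each singular point, in suitable source and target coordinates,*
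$$f(\xi,y,q)=\big(q,\;G(\xi,q)+Q(y)\big),\qquad q\in\mathbb R^4.$$
*Here $Q$ is a nondegenerate quadratic form and $G$ is one of*
$$\begin{aligned}
A_r:&\quad \pm\xi^{r+1}+q_1\xi+\dots+q_{r-1}\xi^{r-1}\qquad(1\le r\le5),\\
D_4:&\quad \xi_1^2\xi_2\pm\xi_2^3+q_1\xi_1+q_2\xi_2+q_3\xi_2^2,\\
D_5:&\quad \xi_1^2\xi_2\pm\xi_2^4+q_1\xi_1+q_2\xi_2+q_3\xi_2^2+q_4\xi_2^3 .
\end{aligned}$$

Call such a map *generic*. The type of a point $p$ is the contact type of the fibre through $p$. In particular, suppose four components of $f$ form a submersion at $p$. Then the remaining component, restricted to their fibre and with its value at $p$ subtracted, equals $G(\xi,0)+Q(y)$ up to a change of coordinates and a nonvanishing factor.

We also write $A_r$ and $D_r$ for the sets of points of these types. They are manifolds of dimension $5-r$, immersed by $f$. Let $\Sigma_j$ be the union of the strata with subscript at least $j$. It is closed.

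**Near $A_r$.** Take any local presentation $f=(q,G(x,q)+Q(y))$ with $x\in\mathbb R$, and write $G_j=\partial_x^jG$. Then
$$\Sigma_j=\{y=0,\ G_1=\dots=G_j=0\},\qquad dG_1,\dots,dG_r\text{ are independent},\qquad G_{r+1}\ne0. \tag{4}$$
This is clear in the normal form. It holds in every presentation because the ideals $(y,G_1,\dots,G_j)$ are intrinsic. The first is generated by the maximal minors of $df$, and the next is obtained by adjoining those of $d(f|_{\Sigma_j})$.

For $p\in A_r$ and $j\le r$, let $V_j(p)\subset\mathbb R^5$ be the limit of $df(T_{p'}A_j)$ as $p'\to p$ in $A_j$. If $q_5$ denotes the last target coordinate, (4) shows that $V_j$ is the common kernel of the independent forms
$$dq_5-d_qG,\quad d_qG_1,\ \dots,\ d_qG_{j-1}. \tag{5}$$
Thus $V_1\supset\dots\supset V_r$ is a flag depending smoothly on $p\in A_r$. We have $\operatorname{codim}V_j=j$, $V_1=\operatorname{im}df$, and $V_r=df(TA_r)$.

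**Near $D_4$.** In the normal form, the critical equations express $q_1,q_2$ as quadratic forms in $(\xi,q_3)$. A singular point lies in $\Sigma_3$ exactly when the Hessian
$$2\begin{pmatrix}\xi_2&\xi_1\\ \xi_1&q_3\pm3\xi_2\end{pmatrix}$$
kills a nonzero real vector $v$ with $v_1^2v_2\pm v_2^3=0$. The solutions are $\xi=0$ and, for the minus sign, also $\xi=(q_3/4,q_3/4)$ and $\xi=(-q_3/4,q_3/4)$.

So $\Sigma_3$ consists of one or three smooth sheets through $D_4$, each with coordinates $(q_3,q_4)$. At $p\in D_4$, the differential $df$ maps the tangent plane of every sheet isomorphically onto the $(q_3,q_4)$-plane. Call this plane $V_3(p)$.

### General position

Let $\pi_j$ be the projection of $\mathbb R^5$ onto its first $j$ coordinates. Put $X_j=\{f_1=\dots=f_j=0\}$, with $X_0=X$. Call $p$ *$j$-polar* if $\pi_{5-j}$ is not injective on $V_j(p)$.

**Lemma 7.** *After a generic map $f$ is composed with almost any affine automorphism of $\mathbb R^5$, the following hold.*

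*(a) On each stratum, $0$ is a regular value of $(f_1,\dots,f_j)$ for $1\le j\le4$.*

*(b) For $1\le r\le4$, the critical points of $f_{5-r}$ on the curve $C_r=A_r\cap X_{4-r}$ are its $r$-polar points. They are nondegenerate, and are not $j$-polar for any $j<r$.*

*(c) No point of $A_4\cap X_1$ is $1$-polar, and no point of $D_4\cap X_1$ is $3$-polar.*

*Proof.* On each stratum consider the map $(V,f)$ to $\mathcal F\times\mathbb R^5$, where $\mathcal F$ is the appropriate partial flag manifold (a point for $D_5$). The affine group acts transitively on this product. By parametric transversality, almost every translate of $(V,f)$ is transverse to every product of a Schubert cell with a subspace $\ker\pi_j$. Here the cells are taken relative to the flag formed by the $\ker\pi_j$.

This gives (a). It also shows that $V$, restricted to the intersection of a stratum with $X_j$, is transverse to all cells.

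The polar conditions define distinct Schubert divisors, so (c) follows. The curve $C_r$ misses all cells of codimension at least two, so none of its points satisfies two polar conditions.

Finally, up to a nonvanishing factor, the derivative of $f_{5-r}$ along $C_r$ is $\det(\pi_{5-r}|_{V_r})$. This Plücker coordinate vanishes simply along the open cell of its divisor, which $C_r$ crosses transversally. This proves (b). ∎

Assume these conclusions. For $1\le r\le4$, let
$$n_r=|A_r\cap X_{5-r}|,\qquad b_r=\text{the number of $r$-polar points of }C_r.$$
Infinite values are harmless in what follows.

**Lemma 8.** *If $X$ is compact, then $n_r\le b_r+n_{r+1}$ for $r=1,2,3$.*

*Proof.* The set $\Sigma_r\cap X_{4-r}$ is compact. By (a), it consists of $C_r$, the $n_{r+1}$ points of $A_{r+1}\cap X_{4-r}$, and, if $r=3$, the points of $D_4\cap X_1$.

At the $A_{r+1}$ points it is a smooth curve, by (4) and (a). At a $D_4$ point, (c) says that $(f_1,f_2)$ are local coordinates on each sheet of $\Sigma_3$. Each sheet therefore contributes a smooth branch on which $f_2$ has no critical point.

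Separating these branches gives a finite union of circles, on which $f_{5-r}$ has at least $n_r$ zeros. By Rolle's theorem it has at least $n_r$ critical points. Each is either an $r$-polar point of $C_r$ or one of the $A_{r+1}$ points. ∎

## 4. The main step

**Proposition 9.** *Let $S$ be normalized with $s\ge6$ and $\#S\ge M$. There is $r\in\{1,\dots,5\}$ such that, for every $\tau\ge3^{r/3}$, some normalized system $S'$ satisfies*
$$s'=s-r,\qquad \nu'\le\nu+3,\qquad \#S'\ge M/5,$$
$$K'\le\frac{3^{r/3}}{\tau}K+O(\nu+1),\qquad \log B'\le\log B+(s'+\nu')\log\tau+O(K+\nu+1).$$

The proof occupies this section. Throughout, $\nu,K,B$ refer to the given system, while $N,E,z,g_i$ refer to the current one.

### 4.1. Preparation

Fix $\lceil M\rceil$ of the points counted by $\#S$. Each of the following operations preserves at least that many nondegenerate critical points, provided the perturbations are small.

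1. Raise the degrees of the last five functions to $2$. Add variables $t_1,t_2$ of weight $1$, and add $t_1^2+t_2^2$ to the last function.

2. Compactify, and perturb constant terms so that
$$X=\{g_1=\dots=g_{E-5}=0\}$$
is regular. It is a compact manifold of dimension $\nu+7$.

3. By Whitney's projection argument, $2(\nu+7)+1$ generic linear forms $\ell_a(Z)$ embed $X$. Add variables $\omega_a$ of weight $1/6$ and functions $\omega_a-\ell_a(Z)$ of degree $1$. This replaces $X$ by a diffeomorphic copy.

4. Add to each of the last five functions a small generic polynomial of ordinary degree at most $6$ in $\omega$. Such polynomials have weighted degree at most $1$, and they realize every $6$-jet at every point of $X$. By parametric transversality, the map
$$f=(g_{E-4},\dots,g_E)|_X$$
is generic.

5. Apply to the last five functions an affine automorphism close to the identity, so that Lemma 7 holds.

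The prepared system is normalized. It has the same $s$ and has excess $\nu+2$. We made $O(\nu+1)$ elementary changes. The retained critical points lie in $A_1\cap X_4$, so Lemma 8 gives
$$M\le n_1\le b_1+b_2+b_3+n_4. \tag{6}$$

### 4.2. Equations for the strata

Write $h=(g_1,\dots,g_{E-1})$ and $\varphi=g_E$.

Let $p\in A_r$, with $r\ge2$, be a point that is not $1$-polar. Then $h$ is a submersion at $p$, and the Hessian of $\varphi$ on the fibre of $h$ has a one-dimensional kernel. Given a linear form $\ell$ in $z$, call such a point *good* if $\ell$ is nonzero on this kernel.

Choose $\ell$ so that the $r$-polar points of $C_r$ for $r=2,3,4$, and the points of $A_4\cap X_1$, are all good. This is possible because there are only countably many such points and, by Lemma 7, none is $1$-polar.

Near a good point, the Morse lemma with parameters gives coordinates $(h,x,y)$ on $\mathbb R^N$ with
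$$x=\ell(z),\qquad \varphi=G(x,h)+Q(y). \tag{7}$$
On $X$ we have $h=(0,q)$ with $q=(f_1,\dots,f_4)$, so (4) and (5) apply.

For $c\in\mathbb R^{E-1}$ define
$$\Phi_c(z,\lambda)=\varphi(z)+\lambda\cdot(h(z)-c).$$
For $m\in\{0,1,2\}$, introduce vectors of variables $v_j\in\mathbb R^N$ and $\lambda_j\in\mathbb R^{E-1}$, and put
$$z(t)=z+\sum_{j=1}^m t^jv_j,\qquad \gamma(t)=\Big(z(t),\ \sum_{j=0}^m t^j\lambda_j\Big).$$
Let $(J_m)$ denote the equations
$$(\nabla\Phi_c)(\gamma(t))\equiv0\pmod{t^{m+1}}\qquad\text{with }c=h(z),$$
together with $\ell(z(t))=\ell(z)+t$ when $m\ge1$. The gradient is taken in $(z,\lambda)$ before $c$ is substituted. For $j\ge1$, let $\Lambda_j$ be the coefficient of $t^j$ in $\Phi_{h(z)}(\gamma(t))$.

**Lemma 10.** *Over a neighbourhood of a good point, the equations of $X$ together with $(J_m)$ are regular. Their solution set projects diffeomorphically onto $\Sigma_{m+1}$. If $m\ge1$, then on this set*
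$$\Lambda_j=G_j/j!\qquad(1\le j\le2m+1).$$

*Proof.* Regard $c\in\{0\}\times\mathbb R^4$ as an independent variable. This gives an equivalent system, since the constant term of the $\lambda$-gradient reads $h(z)=c$.

Write $G(x,h)=G(x,c)+\theta\cdot(h-c)$ with $\theta=\theta(x,h,c)$ smooth, and put $Y=(y,\ h-c,\ \lambda+\theta)$. Then $(x,Y)$ are coordinates on $(z,\lambda)$-space depending smoothly on $c$, and
$$\Phi_c=G(x,c)+\widehat Q(Y)$$
with $\widehat Q$ a nondegenerate quadratic form.

A coordinate change acts diffeomorphically on $m$-jets of curves. It multiplies the gradient along a curve by an invertible matrix modulo $t^{m+1}$. It therefore preserves both the equations and their regularity.

In the new coordinates the equations are
$$Y(t)\equiv0\pmod{t^{m+1}},\qquad G_1=\dots=G_{m+1}=0,$$
with $x(t)=x+t$ if $m\ge1$. The first two assertions follow from (4). Since $\ell$ is linear, $x(t)=x+t$ holds exactly. Hence $\Phi_c(\gamma(t))=G(x+t,c)+O(t^{2m+2})$, which gives the last assertion. ∎

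### 4.3. The five systems

Give $(v_j)_l$ the weight $w_l^*+j$, and give $(\lambda_j)_i$ the weight $\sigma+j-d_i$. Taylor expansion shows the following.

- The $t^j$-coefficients of the $z$-gradient, with the variables $\lambda_j$, form a block $T_j^*$.
- For $j\ge1$, the $t^j$-coefficients of the $\lambda$-gradient, with the variables $v_j$, form a block $T_j$. For $j=0$ these coefficients vanish identically and are omitted.
- The function $\Lambda_j$ is algebraic of degree at most $\sigma+j$.

Define $S_r$ by deleting the last $r$ functions of the prepared system and adding the following equations and their variables.

| $r$ | Added equations | Blocks |
|---|---|---|
| 1 | none | none |
| 2 | $(J_0)$ | $T_0^*$ |
| 3 | $(J_0)$, $dh(v_1)=0$, $\ell(v_1)=1$, $\partial_z^2\Phi(v_1,v_1)=0$ | $T_0^*,T_1$ |
| 4 | $(J_1)$, $\Lambda_3=0$ | $T_0^*,T_1,T_1^*$ |
| 5 | $(J_2)$, $\Lambda_4=0$, $u\Lambda_5=1$, $\Omega=R'$ | $T_0^*,T_1,T_1^*,T_2,T_2^*$ |

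In row 3, the Hessian is evaluated at $(z,\lambda_0)$. In row 5, $u$ is a new variable of weight $1$, and $\Omega$ is the sum of the squares of all variables added in that row. The constant $R'$ is chosen in Lemma 12.

Apart from the blocks, each construction uses $O(1)$ elementary changes. Counting variables and equations gives the next table.

| $r$ | $1+$ number of blocks | Weights at most | Degrees at most | Excess | $3^{r/3}$ |
|---|---|---|---|---|---|
| 1 | 1 | $1$ | $2$ | $\nu+3$ | $1.44\ldots$ |
| 2 | 2 | $\sigma$ | $\sigma$ | $1$ | $2.08\ldots$ |
| 3 | 3 | $\sigma$ | $\sigma+2$ | $\nu+3$ | $3$ |
| 4 | 4 | $\sigma+1$ | $\sigma+3$ | $1$ | $4.32\ldots$ |
| 5 | 6 | $\sigma+2$ | $2\sigma+4$ | $0$ | $6.24\ldots$ |

Consequently, rescaling $S_r$ by any $\tau\ge3^{r/3}$ makes it normalized. By Lemma 3,
$$K(S_r)\le3^{r/3}K+O(\nu+1),\qquad \log B(S_r)\le\log B+O(K+\nu+1). \tag{8}$$

### 4.4. Counting points

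**Lemma 11.** *For $1\le r\le4$ we have $\#S_r\ge b_r$.*

*Proof.* Let $p$ be an $r$-polar point of $C_r$. The constraints of $S_r$ are the equations of $X_{4-r}$ and the added equations. Its last function is $f_{5-r}$. We find a nondegenerate critical point over $p$.

*The case $r=1$.* By Lemma 7(a), the differentials $df_1,df_2,df_3$ are independent at $p$. Since $p$ is $1$-polar, $df_4$ lies in their span. Since $df$ has rank four, $(f_1,f_2,f_3,f_5)$ is a submersion.

The Morse lemma with parameters gives $f_4=\alpha(f_5)+Q(y)$ on $X_3$, with $C_1=\{y=0\}$. By Lemma 7(b), $\alpha'=0$ and $\alpha''\ne0$ at $p$. Thus $p$ is a nondegenerate critical point of $f_4$ on $X_3$.

*The cases $r=2,3,4$.* The point $p$ is good. After eliminating variables by regular equations, the constraints become
$$G_1=\dots=G_{r-2}=0,\qquad G_{r-1}+Q'(\eta)=0 \tag{9}$$
in the variables $(x,q_{5-r},\dots,q_4,\eta)$, with $Q'$ a nondegenerate quadratic form.

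For $r=2,4$ this is Lemma 10, and $\eta$ is absent. For $r=3$, the equations $dh(v_1)=0$ and $\ell(v_1)=1$ say that $v_1=(0,1,\eta)$ in the coordinates (7). On $\ker dh$, the form $\partial_z^2\Phi$ is the Hessian of $\varphi$ on the fibre. Its value on $v_1$ is therefore $G_2+2Q(\eta)$, which gives (9).

Put $a=q_{5-r}$ and $b=q_{6-r}$. The point $p$ is not $(r-1)$-polar. By (5), we can solve the first $r-2$ equations of (9) for $q_{7-r},\dots,q_4$ in terms of $(x,a,b)$. For $r=2$ there is nothing to solve. Let $H(x,a,b)$ be $G_{r-1}$ after this substitution. By (4) and Lemma 7(a), $dH\ne0$ at $p$.

On $\{H=0\}$ we have $G_2=\dots=G_{r-1}=0$. The solved variables therefore have zero $x$-derivative there, so $H_x=G_r$ on $\{H=0\}$. Thus $C_r=\{H=H_x=0\}$. Moreover, $H_x-G_r$ is a multiple of $H$, so at $p$
$$H_x=0,\qquad H_{xx}=G_{r+1}\ne0 .$$

A nonzero tangent vector to $C_r$ at $p$ has $da=0$. Since $H_{xx}\ne0$, it must have $db\ne0$. Hence $H_b=0$ and $H_a\ne0$ at $p$. Differentiating along $C_r$ gives
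$$\frac{d^2a}{db^2}=-\frac{H_{xx}H_{bb}-H_{xb}^2}{H_aH_{xx}}\qquad\text{at }p.$$
This is nonzero by Lemma 7(b), so $\operatorname{Hess}_{x,b}H$ is nondegenerate.

The equation $H+Q'(\eta)=0$ is regular at $(p,\eta=0)$ and defines $a$ as a function of $(x,b,\eta)$. This function has a critical point there, with nondegenerate Hessian
$$-H_a^{-1}\big(\operatorname{Hess}_{x,b}H\oplus\operatorname{Hess}Q'\big).\qquad∎$$

Let $\Gamma$ be the closed set defined by all equations of $S_5$ except $\Omega=R'$.

**Lemma 12.** *The set $\Gamma$ is a regular curve. If $b_5$ is its number of noncompact components, then $n_4\le b_4+b_5$. For each integer $M'\le b_5$, one can choose $R'$ so that $S_5$ has at least $M'$ nondegenerate solutions.*

*Proof.* We first show that every point of $\Gamma$ lies over a good point $z\in X$.

We have $d\varphi+\lambda_0\cdot dh=0$, so $z$ is singular for $f$. Since $df$ has rank four, $(h,\varphi)$ has rank $E-1$. Hence $h$ is a submersion at $z$.

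Put $F=\Phi_{h(z)}-\varphi(z)$, with $z$ now fixed. The equations of $\Gamma$ imply
$$\gamma'(0)\ne0,\qquad \nabla F(\gamma(t))=O(t^3),\qquad F(\gamma(t))=O(t^5). \tag{10}$$
These conditions are invariant under coordinate changes and under multiplication of $F$ by a nonvanishing function.

By the substitution used in Lemma 10, $F$ is the sum of $\varphi-\varphi(z)$ on the fibre of $h$ and a nondegenerate quadratic form in further variables. If $z$ had type $D_4$ or $D_5$, we could therefore assume
$$F=\xi_1^2\xi_2\pm\xi_2^i+\widehat Q(Y),\qquad i\in\{3,4\}.$$
Then (10) gives $Y=O(t^3)$ and $\xi=(\alpha t,\beta t)+O(t^2)$ with $(\alpha,\beta)\ne0$.

- If $i=3$, the gradient condition gives $\alpha\beta=\alpha^2\pm3\beta^2=0$, which is impossible.
- If $i=4$, it gives $\alpha=0$. Then $F(\gamma(t))=\pm\beta^4t^4+O(t^5)$, contradicting (10).

Thus $z$ has type $A_r$ for some $r$. The $t^1$-coefficients of $(J_2)$ put $v_1$ in the kernel of the Hessian of $\varphi$ on the fibre. Since $\ell(v_1)=1$, we have $r\ge2$ and $z$ is good.

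By Lemma 10, $\Gamma$ is regular and projects diffeomorphically onto the open set of good points of $A_4$. This set contains $A_4\cap X_1$. So $f_1$ has $n_4$ zeros and at most $b_4$ critical points on $\Gamma$. Rolle's theorem on each component gives $n_4\le b_4+b_5$.

Every noncompact component is closed in the ambient Euclidean space, hence unbounded. Since $X$ is compact, $\Omega$ is unbounded on it. Given $M'$ such components, a sufficiently large regular value $R'$ of $\Omega|_\Gamma$ is attained on each. The resulting points are nondegenerate solutions of $S_5$. ∎

*Proof of Proposition 9.* By (6) and Lemma 12,
$$M\le b_1+b_2+b_3+b_4+b_5 .$$
Choose $r$ with $b_r\ge M/5$.

If $r\le4$, rescale $S_r$ by $\tau$ and use Lemma 11. If $r=5$, choose $R'$ by Lemma 12, rescale $S_5$ by $\tau$, and apply Lemma 4. That lemma applies because $s-5\ge1$.

In both cases the estimates follow from (8) and (3). ∎

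## 5. Proof of Theorem 1

Suppose the system has at least $M$ nondegenerate solutions. Put $W=k+\sum_i\delta_i$, so that $W\geq n+k$. Give every variable the weight $1/W$. Give $P_i$ the degree $\delta_i/W$ and $L_j$ the degree $1/W$. This is a normalized system with
$$s=k,\qquad \nu=0,\qquad K\le2,\qquad B=B_0:=\delta_1\cdots\delta_n\,W^k .$$
Apply Lemma 4 to obtain a system with $\#S\ge M$.

Put $T=\lceil k^{1/3}\rceil$, and reduce $s$ to zero by the following steps.

- At every $T$-th step, and whenever $s\le5$, apply Lemma 5. For such a step put $r=1$ and $\tau=3$.
- At every other step, apply Proposition 9 with $\tau=3^{r/3}(1+1/T)$.

There are at most $k$ steps, and at most $k/T+5$ of them use Lemma 5. The last step uses Lemma 5, so the final system has $s=\nu=0$. By (2),
$$5^{-k}M\le B_{\rm final}. \tag{11}$$

Lemma 5 resets the excess to zero, and Proposition 9 raises it by at most three. Hence $\nu\le3T$ throughout. At each step,
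$$K'\le\max\Big(\frac23,\ \frac{T}{T+1}\Big)K+O(T),$$
so $K=O(T^2)$ throughout. Summing the estimates for $\log B$ gives
$$\log B_{\rm final}\le\log B_0+\sum_{\rm steps}s'\log\tau+O(kT^2).$$

We have $\log\tau=\frac r3\log3+O(1/T)$ at the steps that use Proposition 9, and $\log\tau=\frac r3\log3+O(1)$ at the others. Also $2rs'\le s^2-s'^2$ at every step, so $\sum rs'\le k^2/2$. Therefore
$$\log B_{\rm final}\le\log B_0+\frac{k^2}{6}\log3+O\Big(\frac{k^2}{T}+kT^2\Big)=\log B_0+\frac{k^2}{6}\log3+O(k^{5/3}).$$

Finally, $W\le(k+1)\sum_i\delta_i$, and the factor $5^k(k+1)^k$ is absorbed in the error term. With (11), this gives
$$M\le3^{k^2/6+Ck^{5/3}}\;\delta_1\cdots\delta_n\,(\delta_1+\dots+\delta_n)^k$$
for an absolute constant $C$. ∎
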